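\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{proposition}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{hy}[theo]{Hypothesis}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Qb}{\bar{\mathbf{Q}}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sM}{\mathscr{M}}
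\newcommand{\sJ}{\mathscr{J}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\les}{\leqslant}
\newcommand{\ges}{\geqslant}
\newcommand{\dia}[1]{\langle #1\rangle}

\begin{document}

\title[Anticyclotomic heights of modular forms]{Non-degeneracy of anticyclotomic heights for modular forms and their ring class twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f$ be a newform of weight two on $\Gamma_0(N)$ and let $A/\Q$ be its abelian variety. Fix an imaginary quadratic field $K$ and a prime $p\nmid N$. The anticyclotomic $\Z_p$-extension $K_\infty/K$ gives rise to a $p$-adic height pairing on the points of $A$ over the ring class fields of $K$. This article bounds from below the rank of that pairing on each component cut out by $f$ and a ring class character. For $f$ without complex multiplication, the bounds hold for every $K$ and every such $p$. They show that the pairing has the largest rank permitted by its symmetries on every component of dimension three.

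The question arises from the work of Bertolini--Longo--Venerucci \cite{BLV}. Suppose that $A=E$ is an elliptic curve, ordinary at $p$. Their main conjectures identify the anticyclotomic $p$-adic $L$-function $L_p(f)$ with a characteristic power series, in the \emph{definite} case (generic sign $+1$) and in the \emph{indefinite} case (generic sign $-1$). To read off the order of vanishing of $L_p(f)$ at the trivial character, one must also control the height. The two eigenspaces of complex conjugation in $E(K)\otimes\Q$, of dimensions $r^+$ and $r^-$, are isotropic, so the height amounts to an $r^+\times r^-$ matrix. The \emph{maximal non-degeneracy} conjecture of Mazur and Bertolini--Darmon (see \cite{BD95,BD96}) predicts that this matrix has rank $\min(r^+,r^-)$. It underlies the order of vanishing conjectured in \cite{BD96}, and the \emph{sign conjecture} of Mazur--Rubin \cite{MR}, which places the universal norms in the larger eigenspace.

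With complex multiplication, $p$-adic heights are accessible to the transcendence theory of linear forms, as shown by Bertrand \cite{Be}; see also the generic non-vanishing theorem of Burungale--Disegni \cite{BuD}. Without it, the height at an ordinary prime involves the unit root subspace of crystalline cohomology, and the problem is no longer linear. The published evidence known to us is then numerical, for instance \cite{Shadow} for $(r^+,r^-)=(2,1)$. A second difficulty appears when $f$ or the character is not rational: the component to be studied is defined by algebraic coefficients and need not contain any actual point. For $p$-adic logarithms, which are linear, this has been dealt with by Burungale--Skinner--Wan \cite{BSW}. We handle both difficulties with one subgroup theorem for semi-abelian varieties, Theorem \ref{subgroup}. In it, abelian subvarieties of the reduction modulo $p$ play the part that periods play over $\C$.

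We now state the results. Fix embeddings of $\Qb$ in $\C$ and in $\Qb_p$, and let $F_f\subset\Qb$ be the field generated by the coefficients $a_n$ of $f$. The following assumptions are in force throughout.

\begin{hy}\label{thehy}\hfill
\begin{enumerate}
\item The form $f$ has no complex multiplication.
\item The prime $p$ does not divide $N$.
\item A root $\alpha$ of $X^2-a_pX+p$ with $\ord_p(\alpha)<1$ has been chosen.
\end{enumerate}
\end{hy}

\begin{remark}
Heights are taken with respect to the $\alpha$-eigenline of Frobenius. If $f$ is ordinary, $\alpha$ is the unit root and this gives the canonical height. Otherwise both roots are allowed. In Theorems A and C the prime $p$ may be split, inert or ramified in $K$, and nothing is assumed on the residual representation.
\end{remark}

For a subfield $L$ of $\Qb$ set
\[
M(L)=(A(L)\otimes\Q)\otimes_{F_f}\Qb .
\]
Let $\chi$ be a ring class character of $K$, of any order and conductor, and let $L/K$ be the extension it cuts out. Write $M^\chi$ for the $\chi$-eigenspace of $M(L)$ and $r(\chi)$ for its dimension. If $\chi^2=1$, complex conjugation splits $M^\chi$ into isotropic eigenspaces $M^{\chi,\pm}$, of dimensions $r^\pm$.

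\begin{theoremA}[Non-degeneracy]\hfill
\begin{enumerate}
\item If $\chi^2=1$, the anticyclotomic height on $M^{\chi,+}\times M^{\chi,-}$ has rank at least
\[
\frac{r^+r^--1}{r^++r^-+2}.
\]
Thus it is non-zero if $r^+r^-\ges2$. Its rank equals $\mu=\min(r^+,r^-)$ if $\max(r^+,r^-)\ges\mu^2+\mu$.
\item If $\chi^2\neq1$, the anticyclotomic height on $M^\chi\times M^{\chi^{-1}}$ has even rank, at least $r(\chi)/2-1$.
\item If $M(\Q)\neq0$, there is at most one $K$ such that $M(K)\neq M(\Q)$ and the anticyclotomic height vanishes on $M(K)$.
\end{enumerate}
In particular, maximal non-degeneracy holds whenever $r(\chi)=3$.
\end{theoremA}

Together with the main conjectures, this gives exact orders of vanishing. For an elliptic curve $E$, let $r^+,r^-$ be the ranks of $E$ and of its twist $E^K$ over $\Q$, and let $s^+,s^-$ be the coranks of their $p$-primary Selmer groups.

\begin{theoremB}[Orders of vanishing]
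Let $(E,K,p)$ satisfy \cite[Hypothesis 1.1]{BLV}, with $E$ ordinary at $p$.
\begin{enumerate}
\item In the indefinite case, let $\epsilon$ be a sign with $r^\epsilon\ges2$ and $r^{-\epsilon}=s^{-\epsilon}=1$. Then the universal norms lie in the $\epsilon$-eigenspace. If moreover $s^\epsilon=2$, then $L_p(f)$ has a simple zero at the trivial character.
\item In the definite case, suppose that $E$ and $E^K$ have analytic rank one. For fixed $E$ and $p$, and for all such $K$ with at most one exception, $L_p(f)$ vanishes to order exactly two at the trivial character.
\end{enumerate}
\end{theoremB}

Both theorems rest on a transcendence statement. Let $\LL\subset\Qb_p$ be the $\Qb$-span of the logarithms of the algebraic numbers which are units in $\Qb_p$. Section \ref{symbol} defines a $\Qb$-bilinear \emph{local symbol}
\[
[\ ,\ ]:M(\Qb)\times M(\Qb)\longrightarrow\Qb_p/\LL .
\]
It is the local height at the chosen place, taken modulo $\LL$.

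\begin{theoremC}[Matrices of local symbols]
Let $s,\ell,g\ges1$. Let $(P_{ia})_{i\les s,\,a\les g}$ and $(Q_{ja})_{j\les\ell,\,a\les g}$ be two families in $M(\Qb)$, each linearly independent over $\Qb$. Every $s\times\ell$ matrix $(h_{ij})$ over $\Qb_p$ such that
\[
h_{ij}\equiv\sum_{a=1}^g[P_{ia},Q_{ja}]\pmod{\LL}
\]
has rank at least $(s\ell-g^2)/(s+\ell+2g)$.
\end{theoremC}

\begin{remark}
These results fall short of the full conjecture. They do not give maximal rank for $(r^+,r^-)=(2,2)$, and they leave one possible exceptional field for $(1,1)$. Theorem C says nothing about a $1\times1$ matrix, so it does not prove Schneider's conjecture in rank one. The case $g=s=1$, $\ell=2$ is an analogue of the strong six exponentials theorem, and the case $g=s=\ell=1$ would be an analogue of the strong four exponentials conjecture.
\end{remark}

Theorem \ref{subgroup} is modelled on the subgroup theorem of Waldschmidt \cite{Wa}, and algebraic coefficients are treated in the manner of Roy \cite{Ro}. The proof uses Laurent's interpolation determinants \cite{La} and Philippon's zero estimate \cite{Ph}. Its analytic input, in Section \ref{schwarz}, starts from the fact that a differential whose crystalline class vanishes on an abelian subvariety $Z$ of the special fibre has a primitive on a whole tube around $Z$. Since $Z$ is proper, that tube carries far fewer functions than a polydisc of the same dimension. We count them on infinitesimal neighbourhoods, as in Hartshorne \cite{Ha} and Bost \cite{Bo}, after a variant of N\'eron's smoothening. In the application, $Z$ is cut out by the Frobenius endomorphism.

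\subsection*{Conventions}
\begin{itemize}
\item For a semi-abelian variety $G$, we write $d_1(G)$ for its toric rank, $d_2(G)$ for the dimension of its abelian quotient, $\pr$ for the projection to that quotient and $\Omega(G)$ for the space of invariant differentials. If $G'$ is a quotient of $G$, we regard $\Omega(G')$ as a subspace of $\Omega(G)$.
\item The letter $\Psi$ denotes a finite extension of $\Q_p$, large enough for the objects under discussion to be defined over it. Its ring of integers, uniformiser and residue field are $O$, $\varpi$ and $\kappa$.
\end{itemize}

\section{Semi-abelian varieties and $p$-adic heights}

\subsection{Logarithms and crystalline classes}\label{classes}
Let $G/\Qb$ be a semi-abelian variety with abelian quotient $B$. We say that $G$ has \emph{good reduction} if $B$ has good reduction at the chosen place above $p$. Then $G$ has a canonical model $\cG/O$, an extension of an abelian scheme $\mathcal B$ by a split torus, and homomorphisms extend to these models. The points of $\cG(\bar\Z_p)$ are called \emph{integral}. Each point of $B(\Qb)$ has an integral lift in $G(\Qb)$, obtained by correcting any lift with rational powers of $p$ in the torus. For integral $x$ and $\omega\in\Omega(G)\otimes\Qb_p$, let $\log_\omega(x)$ be the value of $\omega$ on the $p$-adic logarithm of $x$.

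For a smooth $\kappa$-variety $X$, let $H^1(X)$ be its first convergent cohomology group with coefficients in $\Psi$ (see \cite{Og}). This is a contravariant functor. If $X$ is the special fibre of a smooth formal $O$-scheme, then $H^1(X)$ is the de Rham cohomology of the rigid generic fibre, functorially in the formal scheme. For an abelian variety it is crystalline cohomology tensored with $\Psi$. Each $\omega\in\Omega(G_\Psi)$ thus has a class $[\omega]\in H^1(\cG_\kappa)$.

Since $\kappa$ is finite, there is a homomorphism $\sigma:\mathcal B_\kappa\to\cG_\kappa$ such that $\pr\circ\sigma$ is multiplication by an integer $\nu\ges1$. The quotient $\sigma/\nu$ is unique, because there are no non-zero homomorphisms from an abelian variety to a torus. Put
\begin{equation}\label{retraction}
\rho(\omega)=\nu^{-1}\sigma^*[\omega]\in H^1(\mathcal B_\kappa)=H^1_{\mathrm{dR}}(B_\Psi).
\end{equation}
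The map $\rho$ is functorial in $G$, and on $\Omega(B_\Psi)$ it is the usual inclusion. It is the Frobenius-equivariant projection which normalises differentials of the third kind in \cite{CG}.

\subsection{Coefficients}\label{coefficients}
Let $F\subset\Qb$ be a number field. An \emph{$F$-group} is a semi-abelian variety up to isogeny with an action of $F$. For an $F$-group $G$ over $\Qb$ put
\[
\Omega^F(G)=\{\omega\in\Omega(G):a^*\omega=a\omega\text{ for all }a\in F\}.
\]
This functor is exact. If $G$ has good reduction and $\omega\in\Omega^F(G)\otimes\Qb_p$, then $\log_\omega$ is $F$-linear on the integral points tensored with $\Q$. For a finite extension $F'/F$ one has $\Omega^{F'}(G\otimes_FF')=\Omega^F(G)$, compatibly with $\rho$ and with logarithms.

Assume that $F\supset F_f$, and set $T_F=\mathbf G_m\otimes F$ and $A_F=A\otimes_{F_f}F$. Both have dimension $[F:\Q]$, and both $\Omega^F(T_F)$ and $\Omega^F(A_F)$ are lines. The first has a basis $\mathrm{dlog}$, whose logarithm sends $u\otimes a$ to $a\log_p(u)$. By Hypothesis \ref{thehy}(1) and Ribet's results \cite{Ri}, the field $F_f$ is its own commutant in $\mathrm{End}(A_{\Qb})\otimes\Q$. Hence, over $\Qb$,
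\begin{equation}\label{simple}
\mathrm{End}_F(A_F)=F .
\end{equation}
By Poincar\'e reducibility, every quotient $F$-group of $A_F^g$ is isomorphic to some $A_F^{g'}$.

Let $\pi$ be the Frobenius endomorphism of $A/\F_p$. Its characteristic polynomial over $F_f$ is $X^2-a_pX+p$. The two roots are distinct by \cite{CE}, and therefore are not real. The part of $H^1_{\mathrm{dR}}(A)\otimes\Qb_p$ on which $F_f$ acts through the inclusion $F_f\subset\Qb_p$ is a plane. Let $\mathbf H^\alpha$ be the $\alpha$-eigenline of $\pi^*$ in this plane. Weak admissibility and Hypothesis \ref{thehy}(3) show that $\mathbf H^\alpha$ is complementary to the line of invariant differentials.

\subsection{The local symbol}\label{symbol}
Fix a polarisation of $A$ over $\Q$. Together with the Barsotti--Weil formula and the trace of $F_f$, it identifies $A_F(L)\otimes\Q$ with the $F$-vector space of extensions of $A_F$ by $T_F$ over $L$. Write $G_P$ for the extension given by $P$. There is a unique
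\[
\omega_P\in\Omega^F(G_P)\otimes\Qb_p\quad\text{such that}\quad\omega_P|_{T_F}=\mathrm{dlog}\quad\text{and}\quad\rho(\omega_P)\in\mathbf H^\alpha .
\]

Given $P,Q\in M(\Qb)$, choose $F$ so that both belong to $A_F(\Qb)\otimes\Q$. Choose an integral lift $\tilde Q\in G_P(\Qb)\otimes\Q$ of $Q$ and define
\[
[P,Q]=\log_{\omega_P}(\tilde Q)\bmod\LL .
\]
This is independent of $F$ and of the lift, and it is linear in $Q$. It is linear in $P$ because the normalisation of $\omega_P$ is compatible with Baer sums and push-outs.

\subsection{Global heights}\label{global}
Let $L$ be a number field and let $\lambda=\sum_v\lambda_v$ be a continuous homomorphism from its id\`ele class group to $\Q_p$. On $(\mathcal O_L\otimes\Z_p)^*$ it has the form $\sum_\tau c_\tau\log_p\circ\,\tau$, where $\tau$ runs over the embeddings of $L$ in $\Qb$. For $v\nmid p$ let $\varpi_v$ be a uniformiser of $L_v$.

Let $P,Q\in A_F(L)\otimes\Q$. For each finite place $v$, the valuation on $T_F(L_v)\otimes\Q$ extends uniquely to an $F$-linear map $\mathrm{val}_v:G_P(L_v)\otimes\Q\to F$ which kills the maximal compact subgroup. Choose a lift $\tilde Q\in G_P(L)\otimes\Q$ which is integral at all places above $p$. The \emph{height} is
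\begin{equation}\label{height}
\dia{P,Q}_\lambda=\sum_\tau c_\tau\log_{\omega_{\tau P}}(\tau\tilde Q)+\sum_{v\nmid p\infty}\mathrm{val}_v(\tilde Q)\,\lambda_v(\varpi_v).
\end{equation}
It does not depend on $\tilde Q$, since $\lambda(L^*)=0$, and it defines a $\Qb$-bilinear pairing on $M(L)$. Up to normalisation, this is the $f$-component of the height attached to the splitting $\mathbf H^\alpha$ in \cite{CG,Za,Ne93}. It is symmetric, because $\mathbf H^\alpha$ is isotropic. For an ordinary elliptic curve it is the canonical height of Mazur--Tate and Schneider, by \cite{Co}.

\begin{lemma}\label{congruence}
If all the $c_\tau$ are algebraic, then $\dia{P,Q}_\lambda\equiv\sum_\tau c_\tau[\tau P,\tau Q]\pmod\LL$.
\end{lemma}

\begin{proof}
Let $v\nmid p$, and let $u\in L^*$ generate the $h$-th power of the prime $v$, with $h\ges1$. Then $h\lambda_v(\varpi_v)=-\sum_\tau c_\tau\log_p\tau(u)$. So the second sum in \eqref{height} lies in $\LL$.
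\end{proof}

\section{A Schwarz lemma along the special fibre}\label{schwarz}

In this section $\cG/O$ is an extension of an abelian scheme $\mathcal B$ by a split torus, of relative dimension $d$, with generic fibre $G$. We fix an abelian subvariety $Z\subset\cG_\kappa$ of dimension $z$ and a subspace $\Xi\subset\Omega(G)$ of dimension $c$, and assume that
\begin{equation}\label{exact}
[\omega]|_Z=0\ \text{ in }H^1(Z)\quad\text{for every }\omega\in\Xi .
\end{equation}
Let $V\subset\Lie(G)$ be the annihilator of $\Xi$.

\subsection{Dilatations}
Put $\cG_0=\cG$ and $Z_0=Z$. Given $\cG_j$ and an abelian subvariety $Z_j$ of its special fibre, let $\cG_{j+1}$ be the dilatation of $\cG_j$ along $Z_j$ (see \cite[\S3.2]{BLR}). Locally it is obtained by adjoining $\varpi^{-1}\mathscr I_j$, where $\mathscr I_j$ is the ideal of $Z_j$ in $\cG_j$. It is a smooth group scheme with generic fibre $G$, and
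\begin{equation}\label{lattices}
\Omega(\cG_j)\subset\Omega(\cG_{j+1})\subset\varpi^{-1}\Omega(\cG_j).
\end{equation}
The map $\cG_{j+1,\kappa}\to Z_j$ is a homomorphism and a bundle of affine spaces. Its kernel is therefore unipotent, and is killed by some power $q$ of $p$. Hence $Z_{j+1}=q\,\cG_{j+1,\kappa}$ is an abelian subvariety which maps isogenously onto $Z_j$, and the construction can be repeated. Let $\cX_j$ be the $\varpi$-adic completion of $\cG_j$.

The morphism $\cG_{1,\kappa}\to\cG_\kappa$ factors through $Z$. By \eqref{exact}, each $\omega\in\Xi$ has trivial de Rham class on the generic fibre of $\cX_1$. So there is a unique function
\[
\phi_\omega\in\mathcal O(\cX_1)[1/p]\quad\text{with}\quad d\phi_\omega=\omega\quad\text{and}\quad\phi_\omega(0)=0 .
\]
It is additive, since $\phi_\omega(x+y)-\phi_\omega(x)-\phi_\omega(y)$ has zero differential on a connected space.

\begin{lemma}\label{smoothening}
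For some $j\ges1$ there is a basis $\omega_1,\dots,\omega_c$ of $\Xi$ which is part of an $O$-basis of $\Omega(\cG_j)$ and satisfies $\phi_{\omega_i}\in\mathcal O(\cX_j)$ for all $i$.
\end{lemma}

\begin{proof}
For $j\ges1$ consider the two lattices of $\Xi$
\[
\Xi_j=\{\omega\in\Xi:\phi_\omega\in\mathcal O(\cX_j)\}\ \subset\ \Xi'_j=\Xi\cap\Omega(\cG_j).
\]
It is enough to show that the length of $\Xi'_j/\Xi_j$ decreases strictly as long as it is positive.

By \eqref{lattices} one has $\Xi'_{j+1}\subset\varpi^{-1}\Xi'_j$. If $\omega\in\Xi_j$, the reduction of $\phi_\omega$ is constant on the proper variety $Z_j$, and so vanishes there. Thus $\phi_\omega$ is a section of $\mathscr I_j$, which gives $\varpi^{-1}\Xi_j\subset\Xi_{j+1}$. We show that this last inclusion is strict if $\Xi_j\neq\Xi'_j$.

Choose $\omega\in\Xi_j\cap\varpi\Xi'_j$ outside $\varpi\Xi_j$. The reduction of $\phi_\omega$ has zero differential. It is therefore the $p$-th power of a function, and that function vanishes on $Z_j$. Locally on $\cX_j$ we may then write
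\[
\phi_\omega=h^p+\varpi u\quad\text{with }h\in\mathscr I_j .
\]
On $\cX_{j+1}$ the term $h^p$ is divisible by $\varpi^2$. Hence the reduction of $\varpi^{-1}\phi_\omega$ is locally the pull-back of $u|_{Z_j}$. These restrictions glue to a regular function on $Z_j$ vanishing at the origin, which must be zero. So $\varpi^{-2}\omega$ lies in $\Xi_{j+1}$, while it does not lie in $\varpi^{-1}\Xi_j$.
\end{proof}

Fix such a $j$ and let $\cY\subset\cX_j$ be the common zero locus of the $\phi_{\omega_i}$. It is a smooth formal subgroup of relative dimension $d-c$, its generic fibre has Lie algebra $V$, and its special fibre contains $Z_j$.

Fix also a small lattice in $V$, regarded as a formal polydisc $\mathbf B=\mathrm{Spf}\,O\dia{x_1,\dots,x_{d-c}}$. We take it so small that the exponential defines a morphism $\mathbf B\to\cY$ which is constant modulo $\varpi$. Let $e:\mathbf B\to\cX_0$ be the composite.

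\subsection{Divisibility of determinants}
Let $\sL$ be an ample line bundle on $\mathcal B$. For $n\ges1$ put $\sL_n=\pr^*[n]^*\sL$, a line bundle on $\cG$.

\begin{proposition}\label{divisibility}
There is a constant $C$ with the following property. Let $m,n,R$ be positive integers with
\[
R\ges2Cn^{2z}m^{d-c-z}.
\]
Let $\mu_1,\dots,\mu_R:H^0(\mathbf B,e^*\sL_n)\to O$ be $O$-linear forms, and let $\varphi_1,\dots,\varphi_R\in H^0(\cG,\sL_n)\otimes_O\bar\Z_p$. Then
\[
\big|\det\big(\mu_i(e^*\varphi_k)\big)\big|\les|\varpi|^{Rm/2}.
\]
\end{proposition}

\begin{proof}
By multilinearity we may assume that the $\varphi_k$ are defined over $O$. Put $b=d-c-z$ and let $\sJ$ be the ideal of $Z_j$ in $\cY$. The conormal bundle of the subgroup $Z_j$ in $\cY_\kappa$ is trivial of rank $b$. The bundle $\sJ/\sJ^2$ is an extension of it by the trivial line spanned by $\varpi$. Since $\cY$ and $Z_j$ are regular, $\sJ^i/\sJ^{i+1}$ is the $i$-th symmetric power of $\sJ/\sJ^2$. Consequently $\mathcal O_\cY/\sJ^m$ is a successive extension of at most $m^{b+1}$ copies of $\mathcal O_{Z_j}$.

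The map $Z_j\to\mathcal B_\kappa$ is finite, so $\sL$ pulls back to an ample bundle on $Z_j$. By Riemann--Roch, $\dim_\kappa H^0(Z_j,\sL_n)=Cn^{2z}$ with $C=\dim_\kappa H^0(Z_j,\sL_1)$. It follows that
\[
\mathrm{length}_O\,H^0(\cY,\sL_n/\sJ^m\sL_n)\les Cn^{2z}m^{b+1}\les Rm/2 .
\]

The pull-back of $\sJ$ to $\mathbf B$ is contained in $(\varpi)$. Hence the map $\varphi\mapsto(\mu_i(e^*\varphi))_i$, taken modulo $\varpi^m$, factors through the module just bounded. So the columns of the matrix span a submodule of $(O/\varpi^m)^R$ of length at most $Rm/2$. The cokernel of the matrix therefore has length at least $Rm/2$, as required.
\end{proof}

No bound is imposed here on the degree of the $\varphi_k$ along the torus.

\section{The subgroup theorem}

Let $G/\Qb$ be a semi-abelian variety with good reduction and abelian quotient $B$. Write $d_i=d_i(G)$ and $d=d_1+d_2$. Suppose given
\begin{itemize}
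\item a $\Qb$-subspace $U\subset\Omega(G)$, and a subspace $\Xi\subset U\otimes\Qb_p$ of dimension $c\ges1$;
\item a finitely generated group $\Gamma\subset G(\Qb)$ of integral points, with $\log_\omega(\Gamma)=0$ for all $\omega\in\Xi$;
\item an abelian subvariety $Z$ of the reduction of $G$, of dimension $z$, satisfying \eqref{exact}.
\end{itemize}
For a quotient $G'$ of $G$, let $\ell(G')$ be the rank of the image of $\Gamma$ in $G'$.

\begin{theo}\label{subgroup}
Let $0<\varepsilon<1$ satisfy $\varepsilon(d_1+2d_2-2z)<2c$. Then there is a connected algebraic subgroup $H\neq G$ such that $G'=G/H$ satisfies
\begin{equation}\label{obstruction}
\varepsilon\big(\ell(G')+d_1(G')+2d_2(G')\big)\les2\dim\big(U\cap\Omega(G')\big).
\end{equation}
\end{theo}

The proof occupies the rest of this section.

\subsection{The zero estimate}
We use the following case of \cite[Th\'eor\`eme 2.1]{Ph}.

\begin{theo}[Philippon]\label{philippon}
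Let $G$ be a connected commutative algebraic group of dimension $d$ over $\C$, embedded in a projective space. Assume that near each point of $G\times G$ the group law is given by bihomogeneous forms of degree at most $c_0$ in the second variable. Let $W\subset\Lie(G)$ be a subspace, let $T\ges0$ be an integer, and let $\Sigma\subset G$ be a finite set containing $0$. Write $\Sigma(d)$ for the set of sums of $d$ elements of $\Sigma$.

Suppose that a linear form, not identically zero on $G$, vanishes along $W$ to order greater than $dT$ at each point of $\Sigma(d)$. Then there is a connected algebraic subgroup $H\neq G$ such that
\[
\binom{T+t'}{t'}\cdot\#\big((\Sigma+H)/H\big)\cdot\deg\bar H\les c_0^d\deg\bar G,
\]
where $t'$ is the dimension of the image of $W$ in $\Lie(G/H)$.
\end{theo}

\subsection{Line bundles and metrics}\label{metrics}
Let $Y\cong\Z^{d_1}$ be the character group of the torus of $G$, with the supremum norm $|y|$. Let $\sP$ be the rigidified Poincar\'e bundle on $B\times B^\vee$, and write $\sP_b$ for its restriction to $B\times\{b\}$. The extension $G$ corresponds to a homomorphism $y\mapsto\bar y$ from $Y$ to $B^\vee(\Qb)$, with
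\[
\pr_*\mathcal O_G=\bigoplus_{y\in Y}\sP_{\bar y}.
\]
Thus $\pr^*\sP_{\bar y}^{-1}$ has a tautological nowhere vanishing section $u_y$. The element $u_y(x)$ is multiplicative in $y$ and in $x\in G$ for the two laws of the biextension.

Choose symmetric very ample bundles $\sL$ on $B$ and $\sL'$ on $B^\vee$. We take $\sL$ to be the cube of an ample bundle, and take both so positive that $(\sL\boxtimes\sL')\otimes\sP$ is generated by a finite set $\Theta$ of global sections.

Let $W\subset\Lie(G)$ be the annihilator of $U$, with a basis $\partial_1,\dots,\partial_t$ of invariant vector fields. Fix a number field $k\subset\Qb$ over which $G$, $\Gamma$, the $\partial_i$ and all the objects just chosen are defined. We may assume that $B$ has good reduction at the place $v_0$ of $k$ given by $\Qb\subset\Qb_p$. Take $\Psi\supset k_{v_0}$ large enough for Section \ref{schwarz} to apply. Then $W\subset V$ and $\log(\Gamma)\subset V$. Replacing $\Gamma$ by a subgroup of finite index changes no $\ell(G')$, so we may assume that
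\[
\Gamma\subset e(\mathbf B(O)).
\]
Let $\gamma_1,\dots,\gamma_r$ be generators of $\Gamma$.

Rigidify $\sL$ and $\sL'$, and give $\sL$, $\sL'$ and $\sP$ their canonical metrics at all places (see \cite[\S9.5]{BG}). At places of good reduction these are the metrics of the integral models. The heights they define are the N\'eron--Tate heights, and the two laws on $\sP$ are isometries. Hence
\[
\nu_v(y,x)=\log\|u_y(x)\|_v
\]
is additive in $y$ and in $x$.

\subsection{Proof of Theorem \ref{subgroup}}
Assume that \eqref{obstruction} fails for every $H$. Steps 1 to 4 construct a non-zero algebraic determinant. Steps 5 and 6 show that it contradicts the product formula.

\subsubsection{Step 1: the parameters}
Let $\delta>0$ be small and fixed, and let the integer $m$ tend to infinity. Implied constants never depend on $m$. Put
\[
n=\lfloor m^{(1-\varepsilon)/2}\rfloor,\qquad J=\lfloor m^{1-\varepsilon/2-\delta}\rfloor,\qquad S=\lfloor m^{\varepsilon/2-\delta}\rfloor,\qquad T=\lfloor m^{1-\delta}\rfloor,
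\]
and $R=(2J+1)^{d_1}n^{2d_2}$. Then
\begin{equation}\label{costs}
n^2S^2+J^2/n^2+JS+T\log m=o(m).
\end{equation}
The ratio $R/(n^{2z}m^{d-c-z})$ grows like $m$ to the power
\[
c-\tfrac{\varepsilon}{2}(d_1+2d_2-2z)-\delta d_1,
\]
which is positive for small $\delta$. So the hypothesis of Proposition \ref{divisibility} holds for large $m$.

Let $G'=G/H$ be non-zero, and let $t'$ be the dimension of the image of $W$ in $\Lie(G')$. Then $\dim G'-t'=\dim(U\cap\Omega(G'))$. The quantity
\begin{equation}\label{ratio}
T^{t'}S^{\ell(G')}\big/\big(J^{d_1(G')}n^{2d_2(G')}\big)
\end{equation}
therefore grows at least like $m$ to the power
\[
\tfrac{\varepsilon}{2}\big(\ell(G')+d_1(G')+2d_2(G')\big)-\dim\big(U\cap\Omega(G')\big)-\delta(d+r).
\]
Only finitely many tuples of integers occur here. By our assumption we may fix $\delta$ so small that \eqref{ratio} tends to infinity, uniformly in $H$.

\subsubsection{Step 2: the sections}
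Consider the $R$ pairs $(y,b)$ with $y\in Y$, $|y|\les J$, $b\in B^\vee(\Qb)$ and $nb=\bar y$. For each $b$ choose a non-zero vector $e_b$ in the fibre $\sL'_b$, and an element of $\Theta$ which does not vanish identically on $B\times\{b\}$. Restricting that element and dividing by $e_b$ gives a non-zero section $\theta_b$ of $\sL\otimes\sP_b$. Using the canonical isometry $[n]^*\sP_b\cong\sP_{\bar y}$, define
\[
\varphi_{y,b}=u_y\otimes\pr^*[n]^*\theta_b\in H^0(G,\sL_n).
\]

These sections are linearly independent. Indeed, different $y$ give different weights for the torus, and for fixed $y$ one has
\[
[n]_*\big([n]^*\sL\otimes\sP_{\bar y}\big)=\bigoplus_{nb=\bar y}\sL\otimes\sP_b .
\]
Let $k'/k$ be a finite extension over which all the $b$ and $e_b$ are defined. For a place $w$ of $k'$ above a place $v$ of $k$ one has
\begin{equation}\label{sup}
\|e_b\|_w\cdot\|\varphi_{y,b}(x)\|_w\les C_v\exp\nu_v(y,x).
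\end{equation}
Here $C_v$ is the largest supremum norm of an element of $\Theta$, so it does not depend on $m$.

\subsubsection{Step 3: the zero estimate applied}
Let $\Sigma=\{\sum m_i\gamma_i:0\les m_i\les S\}$. We claim that, for large $m$, no non-zero linear combination of the $\varphi_{y,b}$ vanishes along $W$ to order greater than $dT$ on $\Sigma(d)$.

\begin{proof}
The basis of $Y$ gives a compactification $\bar G$ of $G$, which is a $(\mathbf P^1)^{d_1}$-bundle over $B$. Let $\sM$ be the line bundle of its boundary and put $\sN=[n]^*\sL$. Embed $\bar G$ by the very ample bundle $\sM^J\otimes\pr^*\sN$. Its space of sections is
\[
\bigoplus_{|y|\les J}u_y\cdot H^0(B,\sN\otimes\sP_{\bar y}),
\]
and it contains all the $\varphi_{y,b}$.

We first check that one may take $c_0=2$. Let $\varphi$ be a coordinate of weight $y$ and let $\theta\in H^0(B,\sN)$. By the theorem of the square, $x\mapsto\varphi(x_0+x)\,\theta(\pr(x-x_0))$ is an element of $u_y\cdot H^0(B,\sN^2\otimes\sP_{\bar y})$, which locally depends regularly on $x_0\in G$. Since $\sN$ is the cube of an ample bundle, the multiplication
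\[
H^0(B,\sN\otimes\sP_{\bar y})\otimes H^0(B,\sN)\longrightarrow H^0(B,\sN^2\otimes\sP_{\bar y})
\]
is surjective (see \cite[\S7.3]{BL}). So this element is a quadratic form in the coordinates of $x$. As $\theta$ can be chosen non-zero at any given point, the group law is locally given by such forms.

Next we estimate degrees. The zero and infinity divisors of each factor $\mathbf P^1$ are disjoint and numerically equivalent. Hence $\sM$ is nef and $c_1(\sM)^{d_1+1}$ is numerically trivial, which gives $\deg\bar G\ll J^{d_1}n^{2d_2}$. For a connected subgroup $H$, the number
\[
c_1(\sM)^{d_1(H)}\cdot c_1(\pr^*\sL)^{d_2(H)}\cdot\bar H
\]
is a positive integer, because $\sM$ is ample on the fibres of $\pr$. The other terms in the expansion of $\deg\bar H$ are non-negative, so $\deg\bar H\ges J^{d_1(H)}n^{2d_2(H)}$.

Finally, $\#((\Sigma+H)/H)\ges S^{\ell(G/H)}$. If the claim failed, Theorem \ref{philippon} would provide $H$ for which \eqref{ratio} is bounded independently of $m$. This contradicts Step 1.
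\end{proof}

\subsubsection{Step 4: the determinant}
For each $\gamma\in\Sigma(d)$ choose a local generator $s_\gamma$ of $\sL_n$ at $\gamma$, defined over $k$, and let $e_\gamma$ be its value at $\gamma$. For each multi-index $\tau$ with $|\tau|\les dT$ consider the linear form
\[
\varphi\longmapsto\partial^\tau(\varphi/s_\gamma)(\gamma)
\]
on the span of the $\varphi_{y,b}$. List these forms in order of non-decreasing $|\tau|$, and keep those which are independent of their predecessors. By Step 3, exactly $R$ forms are kept. Evaluating them on the $\varphi_{y,b}$ gives a square matrix, with determinant $\Delta\in k'^*$.

With the kept pairs $(\gamma,\tau)$ and the vectors $e_\gamma$ fixed, $\Delta$ does not depend on the $s_\gamma$. Indeed, by the Leibniz rule, a change of generator adds to the row $(\gamma,\tau)$ a combination of forms of smaller order, and these lie in the span of the earlier kept rows. So at each place we may compute $\Delta$ with analytic generators adapted to that place. They need only be defined along a subspace containing $W$.

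For a place $w$ of $k'$ put
\[
\|\Delta\|_w=|\Delta|_w\prod_{\text{rows}}\|e_\gamma\|_w\prod_{\text{columns}}\|e_b\|_w .
\]
Absolute values extend the usual ones on $\Q$, and $w$ has the weight $d_w=[k'_w:\Q_w]/[k':\Q]$. By the product formula,
\[
\sum_wd_w\log\|\Delta\|_w=-\sum_{\text{rows}}\hat h_{\sL}(n\,\pr\gamma)-\sum_{\text{columns}}\hat h_{\sL'}(b).
\]
Here $\hat h_\sL(n\,\pr\gamma)\ll n^2S^2$ and $\hat h_{\sL'}(b)=\hat h_{\sL'}(\bar y)/n^2\ll J^2/n^2$. Hence \eqref{costs} gives
\begin{equation}\label{lower}
\sum_wd_w\log\|\Delta\|_w\ges-o(Rm).
\end{equation}

\subsubsection{Step 5: the places not above $v_0$}
There is a finite set $\mathcal S$ of places of $k$, independent of $m$, containing $v_0$ and the infinite places, outside which $G$ has good reduction and $\Gamma$, $\Theta$ and the $\partial_i$ are integral. Above a place outside $\mathcal S$, use integral generators of $\sL_n$. This gives $\|\Delta\|_w\les1$.

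Now let $w$ lie above $v\in\mathcal S$. Addition on $B(\C_v)$ is uniformly continuous for the projective distance defined by $\sL$, as is any morphism of projective varieties. So there is a ball $\mathbf D_v$ around $0$ in $\Lie(B)\otimes\C_v$ with the following property: on each translate $a+\exp(\mathbf D_v)$, the projective coordinate which is largest at $a$ generates $\sL$, and its norm is bounded above and below independently of $a$.

Take $a=n\,\pr\gamma$ and pull this generator back. We obtain a generator of $\sL_n$ on the set of points $x=\gamma+\exp(\sum\xi_i\partial_i)$ with $|\xi_i|\les r_v/n$, where $r_v>0$ is fixed. On this set $\nu_v(y,x)\ll JS$, by additivity. Then \eqref{sup} and Cauchy's inequality give
\[
\|e_\gamma\|_w\,\|e_b\|_w\,\big|\partial^\tau(\varphi_{y,b}/s_\gamma)(\gamma)\big|_w\les\exp\big(O(JS+T\log m)\big).
\]
Expand the determinant. Since $\log R!\ll R\log m$, Equation \eqref{costs} yields
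\begin{equation}\label{upper}
\log\|\Delta\|_w\les o(Rm),
\end{equation}
uniformly in $w$.

\subsubsection{Step 6: the places above $v_0$}
Let $w$ be any place of $k'$ above $v_0$. It is induced by a $k$-embedding of $k'$ in $\Qb_p$. The number $\|\Delta\|_w$ is unchanged when the $e_\gamma$ and $e_b$ are rescaled, so we may give them norm one. After multiplication by a fixed power of $\varpi$, the $\varphi_{y,b}$ then belong to $H^0(\cG,\sL_n)\otimes\bar\Z_p$.

The bundle $e^*\sL_n$ on $\mathbf B$ is trivial, since $e$ is constant modulo $\varpi$. Compute the rows with a generator of it. This is legitimate because $\Gamma\subset e(\mathbf B(O))$ and $W\subset V$. A fixed power $\varpi^{i_0}$ makes each $\partial_i$ an integral derivation of $\mathbf B$. So $\varpi^{i_0|\tau|}$ times the row $(\gamma,\tau)$ is given by an $O$-valued linear form on $H^0(\mathbf B,e^*\sL_n)$. Proposition \ref{divisibility} now gives
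\[
\log\|\Delta\|_w\les\tfrac12Rm\log|\varpi|+O(RT).
\]

The places above a given $v$ have total weight $[k_v:\Q_v]/[k:\Q]$, whatever $k'$ is. Adding the last inequality to the estimates of Step 5, we find $\sum_wd_w\log\|\Delta\|_w\les-c_1Rm$ for some fixed $c_1>0$ and all large $m$. This contradicts \eqref{lower} and proves Theorem \ref{subgroup}.\qed

\section{Proof of Theorem C}

Let $c$ be $s$ minus the rank of $(h_{ij})$. The theorem is equivalent to the inequality
\begin{equation}\label{goal}
c\les\frac{(s+g)^2}{s+\ell+2g},
\end{equation}
so we may assume that $c\ges1$.

\subsection{The group attached to the matrix}
Choose a number field $F\supset F_f(\alpha)$ such that all the $P_{ia}$ and $Q_{ja}$ lie in $A_F(\Qb)\otimes\Q$. Choose integral lifts of the $Q_{ja}$ to the groups $G_{P_{ia}}$. Enlarge $F$ so that $h_{ij}$ differs from the resulting sum of logarithms by an $F$-linear combination of logarithms of algebraic numbers which are units in $\Qb_p$. Put $D=[F:\Q]$. Since $\alpha$ is not real, $D\ges2$.

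Let $B=A_F^g$. Let $G_i$ be the push-out of $\prod_aG_{P_{ia}}$ along the sum map $T_F^g\to T_F$, and let $G$ be the fibre product of the $G_i$ over $B$. It is an extension of $B$ by $T_F^s$, so
\[
d_1(G)=sD,\qquad d_2(G)=gD .
\]
Put $U=\Omega^F(G)$. The differential $\sum_a\omega_{P_{ia}}$ descends to $G_i$, and its pull-back to $G$ is an element $\omega_i$ of $U\otimes\Qb_p$. The $\omega_i$ are linearly independent, as one sees on the torus, and $\rho(\omega_i)\in(\mathbf H^\alpha)^g$.

The chosen lifts define an integral lift $\tilde Q_j\in G(\Qb)\otimes\Q$ of $(Q_{ja})_a$. Correcting it by an integral algebraic point of $T_F^s$, we may arrange that
\[
\log_{\omega_i}(\tilde Q_j)=h_{ij}\quad\text{for all }i,j .
\]
Fix a representative of the isogeny class of $G$. Let $\Gamma$ be a finitely generated group of integral points with $\Gamma\otimes\Q=\sum_jF\tilde Q_j$, and put
\[
\Xi=\Big\{\sum_ib_i\omega_i:\ b_i\in\Qb_p,\ \sum_ib_ih_{ij}=0\text{ for all }j\Big\}.
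\]
Then $\dim\Xi=c$. By $F$-linearity, $\log_\omega(\Gamma)=0$ for all $\omega\in\Xi$.

\subsection{The Frobenius subvariety}
The endomorphism $\pi$ acts on the reduction of $B$ and commutes with $F$. Let $\psi$ be a non-zero integer multiple of $\pi-\alpha$ which is an endomorphism of $\mathcal B_\kappa$; here $\alpha$ acts as an element of $F$. With $\sigma$ as in Section \ref{classes}, define
\[
Z=\sigma\big(\psi(\mathcal B_\kappa)\big)\subset\cG_\kappa .
\]

For a prime $q\neq p$, the rational $q$-adic Tate module of $A_F$ is free of rank two over $F\otimes\Q_q$. On it $\pi$ has two distinct eigenvalues in $F$, one of which is $\alpha$. Hence $\pi-\alpha$ has rank one, and
\[
2\dim Z=gD .
\]

Let $\omega\in\Xi$. Both $\pi^*$ and the element $\alpha\in F$ act on $\rho(\omega)\in(\mathbf H^\alpha)^g$ as the scalar $\alpha$. By \eqref{retraction}, $(\sigma\psi)^*[\omega]=0$. The surjection $\mathcal B_\kappa\to Z$ is injective on $H^1$, so $[\omega]|_Z=0$. All the hypotheses of Theorem \ref{subgroup} are thus satisfied, and
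\[
d_1(G)+2d_2(G)-2\dim Z=(s+g)D .
\]

\subsection{The obstructing quotients}
Let $0<\varepsilon<2c/((s+g)D)$. Then $\varepsilon<1$, and Theorem \ref{subgroup} gives a non-zero quotient $G'=G/H$ satisfying \eqref{obstruction}. In particular $U\cap\Omega(G')\neq0$.

An element of $U$ which vanishes on $\Lie(H)$ also vanishes on $F\cdot\Lie(H)$. So replacing $H$ by the $F$-stable subgroup it generates leaves the right side of \eqref{obstruction} unchanged, and does not increase the left side. We may therefore assume that $G'$ is a non-zero $F$-group. By \eqref{simple} it is an extension of $B'\cong A_F^{g'}$ by $T_F^{s'}$, with $g'\les g$ and $s'\les s$. The space $U\cap\Omega(G')=\Omega^F(G')$ has dimension $s'+g'$.

Suppose that $s'>0$. A projection $T_F^{s'}\to T_F$ gives a non-zero vector $(b_i)\in F^s$ such that the extension of $B$ with class $(\sum_ib_iP_{ia})_a$ is pulled back from $B'$. By \eqref{simple}, the $g$ entries of this class then span a space of dimension at most $g'$. They are linearly independent, so $g'=g$. Since $G'\neq0$, it follows that $g'\ges1$ in every case.

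A projection $B'\to A_F$ gives in the same way a non-zero vector $(b'_a)\in F^g$. The image of $\Gamma\otimes\Q$ in $A_F(\Qb)\otimes\Q$ is spanned over $F$ by the $\ell$ independent points $\sum_ab'_aQ_{ja}$. Hence $\ell(G')\ges\ell D$, and \eqref{obstruction} becomes
\[
\frac{\varepsilon D}{2}\les\frac{s'+g'}{\ell+s'+2g'} .
\]
The right side increases with $s'$, and for $s'=0$ it increases with $g'$. Since $s'=0$ or $g'=g$, it is at most $(s+g)/(\ell+s+2g)$. Letting $\varepsilon$ tend to $2c/((s+g)D)$ gives \eqref{goal}.\qed

\begin{remark}
Take $s=g=1$. With $Z=0$ the same argument only excludes a zero row of length four. The subvariety $Z$ lowers this length to two, which is what the case $(r^+,r^-)=(2,1)$ requires.
\end{remark}

\section{Proof of Theorems A and B}

\subsection{Proof of Theorem A}
Let $\lambda_K$ be the anticyclotomic id\`ele class character of $K$, with values in $\Q_p$. Its two coefficients $c_\tau$ are non-zero and opposite. We rescale it by a constant in $\Qb_p^*$ so that they are $1$ and $-1$; this affects neither the ranks nor Lemma \ref{congruence}. The anticyclotomic height over $L$ is the one attached to $\lambda=\lambda_K\circ\mathrm{Norm}_{L/K}$.

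Write $\bar P$ for the complex conjugate of $P$; conjugation acts on the points and is $\Qb$-linear on $M(L)$. It changes the sign of $\lambda$, so
\begin{equation}\label{anti}
\dia{\bar P,\bar Q}_\lambda=-\dia{P,Q}_\lambda .
\end{equation}
For $P\in M^\chi$ and $Q\in M^{\chi^{-1}}$, Lemma \ref{congruence} gives
\begin{equation}\label{two}
\frac{1}{[L:K]}\dia{P,Q}_\lambda\equiv[P,Q]-[\bar P,\bar Q]\pmod\LL .
\end{equation}

\emph{Step 1.} Assume that $\chi^2=1$. For $P\in M^{\chi,+}$ and $Q\in M^{\chi,-}$ the right side of \eqref{two} is $2[P,Q]$. There is nothing to prove if $r^+r^-=0$. Otherwise apply Theorem C with $g=1$ to bases of the two eigenspaces. This gives the stated bound. The bound is positive when $r^+r^-\ges2$, and it exceeds $\mu-1$ when $\max(r^+,r^-)\ges\mu^2+\mu$. This proves (1).

\emph{Step 2.} Assume that $\chi^2\neq1$, and let $(P_i)$ be a basis of $M^\chi$. Then $(\bar P_i)$ is a basis of $M^{\chi^{-1}}$, and the two bases together are linearly independent. Apply Theorem C with $g=2$ and
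\[
(P_{i1},P_{i2})=(P_i,\bar P_i),\qquad(Q_{j1},Q_{j2})=(\bar P_j,-P_j).
\]
By \eqref{two}, the matrix $(\dia{P_i,\bar P_j}_\lambda)$ has rank at least
\[
\frac{r(\chi)^2-4}{2r(\chi)+4}=\frac{r(\chi)}2-1 .
\]
This matrix is alternating, by \eqref{anti} and the symmetry of the height, so its rank is even. This proves (2).

\emph{Step 3.} Suppose that two distinct fields $K_1$ and $K_2$ have the property in (3). Choose non-zero vectors $P\in M(\Q)$ and $Q_j\in M(K_j)$ with $\bar Q_j=-Q_j$. The Galois group of $\Q$ acts on $Q_1$ and $Q_2$ by different characters, so they are linearly independent. By \eqref{two}, $[P,Q_1]=[P,Q_2]=0$. Theorem C would then give the matrix $(0\ \ 0)$ rank at least $1/5$. This contradiction proves (3).

Finally let $r(\chi)=3$. If $\chi^2=1$, then $\{r^+,r^-\}$ is $\{3,0\}$ or $\{2,1\}$, and (1) gives maximal rank. If $\chi^2\neq1$, then (2) gives rank two, the largest rank of an alternating form in three variables.\qed

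\subsection{Proof of Theorem B}
The hypotheses of \cite{BLV} include surjectivity of the mod $p$ representation for a prime $p\ges5$, so $E$ has no complex multiplication and Theorem A applies.

Let $\Lambda$ be the anticyclotomic Iwasawa algebra, with augmentation ideal $I$. Let $X$ be the Pontryagin dual of the Selmer group of $E$ over $K_\infty$. Over the discrete valuation ring $\Lambda_I$ write
\[
X_I\cong\Lambda_I^{e_\infty}\oplus\bigoplus_{j\ges1}(\Lambda_I/I^j)^{e_j}.
\]
We use three known facts.
\begin{itemize}
\item By Mazur's control theorem, $e_\infty+\sum_je_j=s^++s^-$.
\item The anticyclotomic height extends to a symmetric pairing on $H^1_f(K,V_pE)$. Its rank is $e_1$, and its kernel contains the universal norms (see \cite{PR}, \cite{BD95} and \cite[Chapter 11]{Ne06}).
\item By \cite[Theorem A]{BLV} and the structure results accompanying it, in the definite case $e_\infty=0$ and $\ord_IL_p(f)=\sum_jje_j$. In the indefinite case $e_\infty=1$, the universal norms span a line, and $\ord_IL_p(f)=\frac12\sum_jje_j$.
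\end{itemize}
Suppose that points $P$ and $Q$ in opposite eigenspaces satisfy $\dia{P,Q}_\lambda\neq0$. Both are isotropic by \eqref{anti}, so the height is non-degenerate on their span. Hence $e_1\ges2$.

In case (1), Theorem A(1) provides such a pair, with $Q$ spanning the $(-\epsilon)$-eigenspace of $H^1_f(K,V_pE)$. The line of universal norms is stable under complex conjugation, so it lies in one of the two eigenspaces. It also lies in the kernel of the height, so it is not spanned by $Q$. It therefore lies in the $\epsilon$-eigenspace. If $s^\epsilon=2$, then $s^++s^-=3$. This forces $e_1=2$ and $e_j=0$ for $2\les j<\infty$, whence $\ord_IL_p(f)=1$.

In case (2), the theorem of Gross--Zagier and Kolyvagin gives $r^\pm=s^\pm=1$. Theorem A(3) provides such a pair for all $K$ with at most one exception. Then $e_1=2$ and all the other multiplicities vanish, whence $\ord_IL_p(f)=2$.\qed

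\end{document}
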